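\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\ind}{\operatorname{ind}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{An asymptotic formula for the degree of polynomial subgroup growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated virtually nilpotent group of Hirsch length $h$, or a compact $p$-adic analytic group of dimension $h$. We express the abscissa of convergence of the subgroup zeta function of $G$, up to an error $O(h^{15/16})$, in terms of the abelianizations of the finite index subgroups of $G$. The same formula holds for Lie rings and for associative rings. We deduce that every semisimple compact $p$-adic analytic group has degree of subgroup growth $(3-2\sqrt2)h+O(h^{15/16})$, and that the exponent in the count by discriminant of the orders of a number field of degree $n$ is $(\frac32-\sqrt2)n+O(n^{15/16})$.
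\end{abstract}

\maketitle

\section{Introduction}
\noindent Let $G$ be a finitely generated group, abstract or profinite, with $a_m(G)$ subgroups of index $m$. If these numbers grow at most polynomially, then the \emph{subgroup zeta function} $\zeta_G(s)=\sum_m a_m(G)m^{-s}$ of Grunewald, Segal and Smith \cite{GSS} converges on a half-plane. Unless the series is finite, its abscissa of convergence is the \emph{degree of subgroup growth}
\[
\alpha(G):=\inf\Big\{\alpha\geq0:\ \sup_m\, m^{-\alpha}\big(a_1(G)+\cdots+a_m(G)\big)<\infty\Big\}.
\]
We study this number for finitely generated virtually nilpotent groups and for compact $p$-adic analytic groups. We write $h=h(G)$ for the Hirsch length in the first case and for the dimension in the second. The following is known.
\begin{enumerate}[(D1)]
\item $\alpha(G)$ is rational \cite{dS,dSG,Su1}.
\item If $G$ is a $\mathfrak T$-group (finitely generated, torsion-free and nilpotent), then $h/6\leq\alpha(G)\leq h$; see \cite[Theorem 5.6.6]{LS} and \cite{GSS}. Sulca \cite{Su3} lowered the upper bound to $h-\frac12$ in class 2 and to $h-\frac1{c-1}$ in class $c>2$. He also proved that $\alpha(G)$ depends only on the complex Mal'cev completion.
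\item Exact values can be read off in the cases where $\zeta_G(s)$ has been computed. These include the examples in \cite{dSW}, the virtually nilpotent groups of Hirsch length 3 treated by Sulca \cite{Su2}, and three-dimensional $p$-adic groups such as the congruence subgroups of $SL_2(\Z_p)$ \cite{Il,KV}.
\end{enumerate}
The proofs of (D1) go through $p$-adic integration and do not reveal which feature of $G$ is measured by $\alpha(G)$. For nilpotent groups, relating $\alpha(G)$ to the structure of $G$ is part of Problem 1.1 of du Sautoy and Grunewald \cite{dSG2}; see also \cite{Su3}. We give such a relation, with an error of smaller order than $\alpha(G)$.

For a group $H$ and a prime power $q$, let $r_q(H)$ be the largest $r$ such that $H$ maps onto $(\Z/q\Z)^r$. Write $x_+=\max\{x,0\}$. We define $\sigma(G)$ as the infimum of the numbers $\rho\geq0$ for which there is a constant $c$ such that
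\begin{equation}\label{def sigma}
\sum_{p}\sum_{u\geq1}\big(r_{p^u}(H)-\rho\big)_+^2\,\log p\ \leq\ 4\rho\log[G:H]+c\qquad\text{for all $H\leq G$ of finite index.}
\end{equation}
This definition involves no counting of subgroups: it compares the abelianization of each $H$ with its index. Now let $L$ be a Lie ring or an associative ring, additively isomorphic to $\Z^n$ or $\Z_p^n$. We define $\alpha(L)$ and $\sigma(L)$ in the same way, using the finite index subrings $B$ and the additive groups $B/B^2$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item If $G$ is a finitely generated virtually nilpotent group or a compact $p$-adic analytic group, and $h=h(G)\geq1$, then
\[
\sigma(G)-1\leq\alpha(G)\leq\sigma(G)+Ch^{15/16}.
\]
Here $\sigma(G)$ may be replaced by $\sigma(L)$, for any Lie ring $L$ that is a full lattice in the Lie algebra of $G$.
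\item If $L$ is a Lie or associative ring additively isomorphic to $\Z^n$ or $\Z_p^n$, with $n\geq1$, then
\[
\sigma(L)-1\leq\alpha(L)\leq\sigma(L)+Cn^{15/16}.
\]
\end{enumerate}
\end{theorem}

One always has $\sigma(L)\geq(3-2\sqrt2)n$, so the relative error is $O(h^{-1/16})$. The lower bounds in the theorem are elementary, and the work lies in the upper bounds. In many cases $\sigma$ can be computed by invariant theory.

\begin{corollary}\label{cor semisimple}
If $G$ is a compact $p$-adic analytic group whose Lie algebra is semisimple of dimension $h$, then $\alpha(G)=(3-2\sqrt2)h+O(h^{15/16})$. In particular, uniformly in $p$,
\[
\alpha(SL_d(\Z_p))=(3-2\sqrt2)d^2+O(d^{15/8}).
\]
\end{corollary}

Let $K$ be a number field of degree $n$. The number of orders of $K$ with absolute discriminant at most $X$ is $X^{\alpha_K+o(1)}$ for some rational $\alpha_K$ \cite{KMT}, and $\alpha_K$ depends only on $n$ \cite{Su3}.

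\begin{corollary}\label{cor orders}
$\alpha_K=(\tfrac32-\sqrt2)n+O(n^{15/16})$.
\end{corollary}

The lower bound here is due to Brakenhoff \cite{Br}; see also \cite{Is,PS}. The best earlier upper bound that we know of is $\alpha_K\leq\frac n4-\frac7{12}$ for $n>5$ \cite{KMT}. Brakenhoff's bound comes from the lattices between $p^{2a}L$ and $p^aL$, all of which are subrings, and so does the constant $3-2\sqrt2$ in the lower bounds for groups (cf.\ \cite[Section 5.6]{LS}). The two corollaries show that this construction is asymptotically optimal in the semisimple case.

For the last application, call a bilinear map $V\times V\to W$ \emph{semistable} if some homogeneous $SL(V)\times SL(W)$-invariant polynomial of positive degree does not vanish at it.

\begin{corollary}\label{cor class 2}
Let $N$ be a $\mathfrak T$-group of class 2 and Hirsch length $h$, with Lie algebra $\mathfrak n$. Put $V=\mathfrak n/[\mathfrak n,\mathfrak n]$ and $v=\dim V$. If the bracket $V\times V\to[\mathfrak n,\mathfrak n]$ is semistable, then
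\[
\alpha(N)=\max\big\{v,\ h+v-\sqrt{v^2+2hv}\big\}+O(h^{15/16}).
\]
\end{corollary}

\begin{remark}
That most subgroups should come from abelian sections is a familiar principle for congruence subgroups of arithmetic groups \cite{GLP,LN}, where the growth is not polynomial. Our proof uses different methods, which owe something to three other sources. Sims \cite{Si} exploited the fact that a small set of elements may already generate all commutators. The container method \cite{BMS,ST} locates each member of a large family by means of a small sample of its elements. Lemma \ref{compression} is an analogue, for finite abelian groups, of a result of Flanders \cite{Fl} on spaces of matrices of bounded rank.
\end{remark}

The plan is as follows. In Section \ref{S2} we show that any family of subrings has a large subfamily whose members lie, up to a small error, between two fixed lattices. In Section \ref{S3} we use this to bound the coefficients of the local zeta functions. Theorem \ref{main} is deduced in Section \ref{S4}, and the corollaries in Section \ref{S5}.

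\medskip
\emph{Notation and conventions}

\smallskip
\noindent A \emph{ring} is a Lie ring or an associative ring, and subrings need not contain an identity. The product is written $xy$ in both cases, $XY$ is the span of the products, and $X^2=XX$.

The \emph{rank} of a finitely generated $\Z_p$-module $A$ is its minimal number of generators, and $\lambda_u(A)$ is the rank of $p^{u-1}A$. Thus $\lambda_u(A)=r_{p^u}(A)$. This number is non-increasing in $u$ and does not increase on passing to a submodule or a quotient. We put
\[
S_\rho(A):=\sum_{u\geq1}(\lambda_u(A)-\rho)_+^2 .
\]
If $A$ is finite, its \emph{length} is $\ell(A)=\log_p|A|=\sum_u\lambda_u(A)$. The \emph{colength} of $A'\leq A$ is $\ell(A/A')$. A \emph{lattice} in $L\cong\Z_p^n$ is an additive subgroup $D$ of finite index, and $\ind D=\ell(L/D)$. Constants implied by $O(\cdot)$ are absolute unless stated otherwise.

\section{Bilinear forms and families of subrings}\label{S2}

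\subsection{Two lemmas on bilinear forms}
Let $U$ and $V$ be finite abelian $p$-groups. A \emph{form} is a biadditive map $\beta:U\times V\to\Q/\Z$. Its \emph{length} $\ell(\beta)$ is the length of the image of $U$ in the dual group $V^\vee$. This equals the colength of the left radical in $U$, and also that of the right radical in $V$.

\begin{lemma}\label{compression}
Let $\mc F$ be an additive group of forms on $U\times V$, all of length at most $\delta$. Then there are subgroups $U'\leq U$ and $V'\leq V$, each of colength at most $2\delta$, such that every member of $\mc F$ vanishes on $U'\times V'$.
\end{lemma}
\begin{proof}
If a form $\theta$ on $X\times Y$ vanishes on $X_0\times Y_0$, then
\begin{equation}\label{triangular}
\ell(\theta)\geq\ell(\theta|_{X_0\times Y})+\ell(\theta|_{X\times Y_0}).
\end{equation}
Indeed, the image of $X$ in $Y^\vee$ maps onto its image in $Y_0^\vee$, and the kernel contains the image of $X_0$.

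Choose $\beta\in\mc F$ of maximal length, with radicals $U_1$ and $V_1$. Let $\gamma\in\mc F$, and let $\gamma_1$ be its restriction to $U_1\times V_1$. On $(U\oplus U_1)\times(V\oplus V_1)$ consider
\begin{align*}
\theta((u,u'),(v,v'))&=(\beta+\gamma)(u,v)-\gamma(u-u',v-v')\\
&=\beta(u,v)+\gamma(u,v')+\gamma(u',v)-\gamma(u',v').
\end{align*}
The first expression gives $\ell(\theta)\leq\ell(\beta+\gamma)+\ell(\gamma)\leq2\ell(\beta)$. By the second, $\theta$ vanishes on $(U_1\oplus0)\times(V\oplus0)$. Hence \eqref{triangular} gives $\ell(\theta)\geq\ell(\gamma_1)+\ell(\theta')$, where $\theta'((u,u'),v)=\beta(u,v)+\gamma(u',v)$. In turn $\theta'$ vanishes on $(U\oplus0)\times V_1$, so $\ell(\theta')\geq\ell(\beta)+\ell(\gamma_1)$. It follows that $\ell(\gamma_1)\leq\ell(\beta)/2$.

Thus, on subgroups of colength at most $\delta$, all the forms have length at most $\delta/2$. We repeat the argument until the lengths are zero. The total colength on each side is at most $\delta+\delta/2+\cdots=2\delta$.
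\end{proof}

\begin{lemma}\label{sampling}
Assume that $U$ and $V$ have rank at most $n$, let $\beta$ be a form on $U\times V$, and let $1\leq k\leq 2n$. Choose $x_1,\ldots,x_k\in U$ and $y_1,\ldots,y_k\in V$ uniformly and independently. The probability that $\beta(x_a,y_b)=0$ for all $a,b$ is at most $p^{-k^2\ell(\beta)/(4n)}$.
\end{lemma}
\begin{proof}
Let $\pi(k,k')$ be the corresponding probability for $k$ elements of $U$ and $k'$ elements of $V$. Let $M$ be the image of $U$ in $V^\vee$, and let $T\leq M$ be generated by the images of the $x_a$. Then $\pi(k,k')$ is the expected value of $|T|^{-k'}$. By Jensen's inequality, $\pi(k,k)\leq\pi(k,2n)^{k/(2n)}$. Exchanging the roles of $U$ and $V$ gives $\pi(k,2n)\leq\pi(2n,2n)^{k/(2n)}$. Since $M$ has at most $|M|^n$ subgroups,
\[
\pi(2n,2n)\leq\sum_{T\leq M}\Big(\frac{|T|}{|M|}\Big)^{2n}|T|^{-2n}\leq|M|^{-n}=p^{-n\ell(\beta)}.
\]
The three inequalities together prove the lemma.
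\end{proof}

\subsection{Approximating a family of subrings}
From here to the end of Section \ref{S3}, $L$ is a ring additively isomorphic to $\Z_p^n$, and
\[
t:=n^{15/16},\qquad k:=\lceil t\rceil\leq n.
\]
By taking successive kernels of homomorphisms to $\Z/p\Z$, one sees that a lattice has at most $p^{nd}$ sublattices of colength at most $d$. Dually, it has colength at most $d$ in at most $p^{nd}$ lattices. We use these two bounds without further comment.

\begin{proposition}\label{containers}
Let $s\geq1$ be an integer and put $\delta=8n^{1/8}s$. Let $\mc B$ be a non-empty family of subrings $B\supseteq p^sL$ with $\ind B\leq i$. Then there are lattices $D,W\subseteq L$ with $D^2\subseteq W$, and a subfamily $\mc B'\subseteq\mc B$ with $|\mc B|\leq4p^{3ki+4n\delta}|\mc B'|$, such that
\begin{equation}\label{approx}
\ell(B/(B\cap D))\leq6\delta\quad\text{and}\quad\ell(W/(W\cap B))\leq2\delta\qquad\text{for all }B\in\mc B'.
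\end{equation}
\end{proposition}
\begin{proof}
We work in the finite ring $\bar L=L/p^sL$ and identify each $B$ with its image. Since $k^2\delta/(4n)\geq2ns$, Lemma \ref{sampling} and the union bound give the following statement.
\begin{enumerate}
\item[$(*)$] Given at most $p^{ns}$ forms on a product of two groups of rank at most $n$, with probability at least $1/2$ all those that vanish on the random sample have length at most $\delta$.
\end{enumerate}

A triple $(x,y,x')\in\bar L^k\times\bar L^k\times\bar L^k$ determines the additive subgroups
\[
W_1=\langle x_ay_b:\ a,b\leq k\rangle,\qquad V_2=\{v\in\bar L:\ x'_av\in W_1\text{ for all }a\}.
\]
For a subgroup $W\supseteq W_1$ put $D_W=\{u\in V_2: uV_2\subseteq W\}$, so that $D_W^2\subseteq W$. Call the triple \emph{good for $B$} if $W_1\subseteq B$ and there is $W\supseteq W_1$ with $\ell(W/W_1)\leq2\delta$ and $\ell(B/(B\cap D_W))\leq6\delta$.

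Fix $B\in\mc B$. Apply $(*)$ to the forms $(u,v)\mapsto\chi(uv)$ on $B\times B$, for $\chi\in\bar L^\vee$. For at least half of the pairs $(x,y)\in B^k\times B^k$, every $\chi$ in the annihilator $W_1^\perp$ gives a form of length at most $\delta$. Fix such a pair. Then $W_1\subseteq B$, and Lemma \ref{compression} provides $U_1,V_1\leq B$ of colength at most $2\delta$ with $U_1V_1\subseteq W_1$.

Next apply $(*)$ to the forms $(u,\chi)\mapsto\chi(uv)$ on $U_1\times W_1^\perp$, for $v\in\bar L$, and call $x'$ the sample taken from $U_1$. The forms given by $v\in V_2$ vanish on the sample, whichever characters are chosen. So for at least half of the $x'\in U_1^k$ they all have length at most $\delta$. For such an $x'$, Lemma \ref{compression} provides $U_2\leq U_1$ of colength at most $2\delta$ and $W\supseteq W_1$ with $\ell(W/W_1)\leq2\delta$, such that $U_2V_2\subseteq W$. Since $V_1\subseteq V_2$, the group $D_W$ contains $U_2\cap V_1$, which has colength at most $6\delta$ in $B$. Hence $(x,y,x')$ is good for $B$.

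We have shown that the proportion of all triples that are good for $B$ is at least $\frac14p^{-2ki-k(i+2\delta)}$. By double counting, some triple is good for at least this proportion of $\mc B$. Given the triple, there are at most $p^{2n\delta}$ possibilities for $W$. Choose the most frequent one, put $D=D_W$, and take preimages in $L$.
\end{proof}

\section{Counting subrings of $p$-power index}\label{S3}
\noindent Throughout this section we fix $0\leq\rho\leq n$ and $c\geq0$, and we assume that
\begin{equation}\label{H}
S_\rho(B/B^2)\leq4\rho\ind B+c\qquad\text{for every subring $B\subseteq L$ of finite index.}
\end{equation}

\begin{theorem}\label{local}
There are an absolute constant $C_0$ and a constant $\kappa$ depending only on $n$ such that, for every $i\geq1$, the number of subrings of index $p^i$ in $L$ is at most
\[
\big((i+1)p^c\big)^{\kappa}\,p^{(\rho+C_0t)i}.
\]
\end{theorem}

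\subsection{Subgroups of abelian groups}
Let $A$ be a finite abelian $p$-group of rank at most $n$, and write $\lambda_u=\lambda_u(A)$. Let $\mu_1\geq\mu_2\geq\cdots$ be integers with $0\leq\mu_u\leq\lambda_u$. By Birkhoff's formula \cite{Bu}, the number of $A'\leq A$ with $\lambda_u(A/A')=\mu_u$ for all $u$ is
\[
\prod_{u\geq1}p^{\mu_{u+1}(\lambda_u-\mu_u)}\binom{\lambda_u-\mu_{u+1}}{\mu_u-\mu_{u+1}}_p .
\]
At most $n$ of the Gaussian binomials differ from 1, and each is at most 4 times its leading term. So this number lies between
\begin{equation}\label{Birkhoff}
p^{\sum_u\mu_u(\lambda_u-\mu_u)}\qquad\text{and}\qquad4^n\,p^{\sum_u\mu_u(\lambda_u-\mu_u)}.
\end{equation}

\begin{lemma}\label{abelian}
Let $A$ be a $\Z_p$-module of rank at most $n$.
\begin{enumerate}
\item If $A$ is finite, it has at most $4^n(j+1)^np^{\rho j+S_\rho(A)/4}$ subgroups of colength at most $j$.
\item If $M$ has rank at most $K$ and length at most $j$, then $\ell(\on{Hom}(A,M))\leq(\rho+t)j+KS_\rho(A)/(4t)$.
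\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $(j+1)^n$ abelian $p$-groups of rank at most $n$ and length at most $j$. So (1) follows from \eqref{Birkhoff} and the inequality $\mu(\lambda-\mu)\leq\rho\mu+\frac14(\lambda-\rho)_+^2$. For (2), use the identity $\ell(\on{Hom}(A,M))=\sum_u\lambda_u(A)\lambda_u(M)$ and the inequality $\lambda\leq\rho+t+(\lambda-\rho)_+^2/(4t)$.
\end{proof}

\subsection{Two consequences of the hypothesis}
The lattice $D$ of Proposition \ref{containers} need not be a subring. The next lemma extends \eqref{H} to lattices that are nearly closed under multiplication. It depends on the Jacobi identity or on associativity.

\begin{lemma}\label{repair}
Let $D\subseteq L$ be a lattice and put $e=\ell((D^2+D)/D)$. Then
\[
S_\rho\big(D/(D\cap D^2)\big)\leq4\rho\ind D+c+O(n^{3/2}e).
\]
\end{lemma}
\begin{proof}
Put $Z=(D^2+D)/D$, $r=\lceil\sqrt n\rceil$ and $a=\lfloor e/r\rfloor$. Let $D_1=p^aD$ and $D_2=D_1+D_1^2$. Then $D_2/D_1\cong p^aZ$ has length at most $e$ and rank $\lambda_{a+1}(Z)\leq e/(a+1)<r$. By Nakayama's lemma it is generated by the images of $r$ products $x_by_b$ with $x_b,y_b\in D_1$. The lattice
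\[
D_3=\{w\in D_1:\ y_bw\in D_1\text{ and }wx_b\in D_1\text{ for all }b\}
\]
has colength at most $2re$ in $D_1$. Let $w\in D_3$. In the associative case, $(x_by_b)w=x_b(y_bw)$ and $w(x_by_b)=(wx_b)y_b$ lie in $D_1^2$. In the Lie case, so does $(x_by_b)w=x_b(y_bw)+y_b(wx_b)$. Therefore $D_3$ is contained in
\[
E=\{w\in D_2:\ wD_2+D_2w\subseteq D_1^2\}.
\]

We claim that $E$ is a subring. First, $E^2\subseteq D_1^2\subseteq D_2$. Now let $w,w'\in E$ and $v\in D_2$. The product $(ww')v$ equals $w(w'v)$ or $w(w'v)-w'(wv)$. As $w'v$ and $wv$ lie in $D_1^2\subseteq D_2$, this product lies in $D_1^2$. The same holds for $v(ww')$, which proves the claim. Note that $\ind E\leq\ind D+na+2re=\ind D+O(\sqrt n\,e)$.

The module $A_1=D_1/(D_1\cap D_1^2)\cong D/(D\cap p^aD^2)$ maps onto $D/(D\cap D^2)$. The image $A_3$ of $D_3$ in $A_1$ has colength at most $2re$. Comparing torsion submodules, we get $\sum_u(\lambda_u(A_1)-\lambda_u(A_3))\leq2re$, whence $S_\rho(A_1)\leq S_\rho(A_3)+4nre$. Finally, $A_3$ embeds in $E/(E\cap D_1^2)$, which is a quotient of $E/E^2$. So $S_\rho(A_3)\leq S_\rho(E/E^2)$, and we conclude by applying \eqref{H} to $E$.
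\end{proof}

Let $M$ be a $B$-bimodule; in the Lie case this means a module, with $mx=-xm$. We denote by $\on{Der}(B,M)$ the group of additive maps $d:B\to M$ with $d(xy)=x\,d(y)+d(x)\,y$.

\begin{lemma}\label{derivations}
Let $B\subseteq L$ be a subring with $\ind B\leq i$, and let $M$ be a $B$-bimodule of length $j$ and rank at most $K=n^{7/16}$. Then
\[
\ell(\on{Der}(B,M))\leq(\rho+5t)j+\sqrt n\,i+c.
\]
\end{lemma}
\begin{proof}
The two-sided annihilator $E$ of $M$ is an ideal of $B$. Its colength is at most $2\ell(\on{End}M)\leq2Kj$. The derivations that vanish on $E$ lie in $\on{Hom}(B/E,M)$, which has length at most $2K^2j$. The restriction of any derivation to $E$ lies in $\on{Hom}(E/E^2,M)$. By Lemma \ref{abelian}(2) and \eqref{H},
\[
\ell(\on{Der}(B,M))\leq2K^2j+(\rho+t)j+\frac K{4t}\big(4n(i+2Kj)+c\big).
\]
It remains to note that $K/t=n^{-1/2}$ and $K^2\leq\sqrt n\,K=t$.
\end{proof}

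\subsection{Proof of Theorem \ref{local}}
Call a factor \emph{negligible} if it is bounded by a power of $(i+1)p^c$ whose exponent depends only on $n$. Put
\[
K_1=n^{11/16},\qquad K_2=n^{7/16},\qquad s_a=\lfloor i/K_a\rfloor,\qquad\delta_a=8n^{1/8}s_a\qquad(a=1,2).
\]
For a subring $B$ with $\ind B=i$, consider the subrings $B_s=B+p^sL$. We have $B_0=L$, and $B_s=B$ for $s\geq i$. The rank of $B_s/B$ is $\lambda_{s+1}(L/B)\leq i/(s+1)$. Hence
\begin{equation}\label{rank}
B_s/B\ \text{ has rank at most $K_a$ whenever }s\geq s_a.
\end{equation}
We choose $B_{s_1}$ first, then $B_{s_2}$, and then we repeatedly double $s$ until $s\geq i$. If $s_2=0$, we pass from $s=0$ to $s=1$ before doubling. There are $O(\log2n)$ stages. At the cost of a negligible factor we may fix the colength of each term in the preceding one. These colengths add up to $i$.

The first two stages use the following construction, and either is omitted if the corresponding $s_a$ is zero. Apply Proposition \ref{containers}, with $s=s_a$ and $\delta=\delta_a$, to the family $\mc B$ of the possible subrings $R=B_{s_a}$. We obtain $D$, $W$ and $\mc B'$. Put $A=D/(D\cap W)$. By \eqref{approx}, $\ell(W/(W\cap D))\leq8\delta$ and $\ind D\leq i+6\delta$. So Lemma \ref{repair} gives
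\begin{equation}\label{SA}
S_\rho(A)\leq4\rho\ind D+c+O(n^{3/2}\delta).
\end{equation}
For a lattice $R$, let $R^\flat=(R\cap D)+(W\cap D)$; it corresponds to a subgroup of $A$. If $R\in\mc B'$, then $R\cap D$ has colength at most $2\delta$ in $R^\flat$ and at most $6\delta$ in $R$. Thus each value of $R^\flat$ arises from at most $p^{8n\delta}$ members of $\mc B'$, and
\begin{equation}\label{reduction}
|\mc B|\leq4p^{3ki+12n\delta}\,|\{R^\flat:R\in\mc B'\}|.
\end{equation}

\smallskip
\emph{Choice of $R=B_{s_1}$.} Let $j=\ind R$. For $R\in\mc B'$, the colength of $R^\flat$ in $D$ is at most $j+6\delta_1-\ind D$. By Lemma \ref{abelian}(1) and \eqref{SA}, the number of possible $R^\flat$ is at most a negligible factor times $p^f$, where
\[
f=\rho(j+6\delta_1-\ind D)+\rho\ind D+O(n^{3/2}\delta_1)=\rho j+O(n^{3/2}\delta_1).
\]
Since $n^{3/2}\delta_1\leq8ti$, inequality \eqref{reduction} shows that this stage contributes $p^{\rho j+O(ti)}$, up to a negligible factor.

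\smallskip
\emph{Choice of $R=B_{s_2}$, given $P=B_{s_1}$.} Let $j=\ell(P/R)$. The group $P^\flat/R^\flat$ is a quotient of $(P\cap D)/(R\cap D)$, which embeds in $P/R$. So it has length at most $j$ and, by \eqref{rank}, rank at most $K_1$. Thus $R^\flat$ is determined by a homomorphism from the fixed subgroup $P^\flat/(D\cap W)$ of $A$ to one of at most $(j+1)^n$ groups of that kind. By Lemma \ref{abelian}(2) and \eqref{SA}, the number of possible $R^\flat$ is at most a negligible factor times $p^f$, where
\[
f=(\rho+t)j+\frac{K_1}{t}\,O(ni+n^{3/2}\delta_2).
\]
Now $K_1/t=n^{-1/4}$, $n^{3/2}\delta_2\leq8n^{19/16}i$ and $n\delta_2\leq8n^{11/16}i$. By \eqref{reduction}, this stage also contributes $p^{\rho j+O(ti)}$, up to a negligible factor.

\smallskip
\emph{Choice of $B_1$, when $s_2=0$.} Let $j=\ind B_1$, so that $j\leq K_2$ by \eqref{rank}. The subalgebras of codimension $j$ in $L/pL$ are the $\mathbb F_p$-points of a closed subscheme of a Grassmannian. On each standard affine chart it is defined by equations of degree at most 3 in at most $n^2$ variables. Its tangent space at $B_1/pL$ is $\on{Der}(B_1/pL,L/B_1)$. By Lemma \ref{derivations}, every irreducible component through such a point therefore has dimension at most $f=(\rho+5t)j+\sqrt n\,i+c$. By B\'ezout's theorem, the degrees of the components in a chart add up to at most $3^{n^2}$. An affine variety of dimension $d$ and degree $\Delta$ has at most $\Delta p^d$ points over $\mathbb F_p$. So there are at most $2^n3^{n^2}p^f$ choices.

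\smallskip
\emph{Choice of $B_{2s}$, given $B_s$, for $s\geq\max\{s_2,1\}$.} Let $j=\ell(B_s/B_{2s})$, $J=p^sL$ and $I=B_{2s}\cap J$. We have $B_{2s}+J=B_s$ and $J^2\subseteq I$. So $I$ is an ideal of $B_s$, and $M=J/I$ is an ideal of square zero in $B_s/I$. Moreover $M\cong B_s/B_{2s}$ has length $j$ and rank at most $K_2$.

The lattice $I$ contains $p^sB_s$, and $J/p^sB_s\cong L/B_s$ has order at most $p^i$. The annihilator of $I$ in the dual of this group has rank at most $K_2$, so there are at most $p^{K_2i}$ choices for $I$. Given $I$, the subring $B_{2s}/I$ is a complement of $M$ in $B_s/I$. If such complements exist, they are in bijection with $\on{Der}(B_s/J,M)$. By Lemma \ref{derivations}, this stage contributes at most $p^{(\rho+5t)j+2\sqrt n\,i+c}$.

\smallskip
We multiply the contributions of all the stages. The numbers $j$ add up to $i$, and $\sqrt n\log2n=O(t)$. The product is therefore at most a negligible factor times $p^{(\rho+O(t))i}$. \qed

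\section{From rings to groups}\label{S4}

\subsection{The lower bound}
\begin{lemma}\label{lower}
For $G$ and $L$ as in Theorem \ref{main}, $\sigma(G)\leq\alpha(G)+1$ and $\sigma(L)\leq\alpha(L)+1$.
\end{lemma}
\begin{proof}
Let $1\leq\rho<\sigma(G)$ and $c>0$. There is a subgroup $H$ for which \eqref{def sigma} fails, and it still fails when the sum is restricted to $p^u\leq Q$ for some $Q$. For $q=p^u\leq Q$ put $x_q=(r_q(H)-\rho)_+$ and $\mu_q=\lceil x_q/2\rceil$. Since $x_q/2\leq\mu_q<x_q/2+1$, we have
\[
\mu_q(r_q(H)-\mu_q)\geq(\rho-1)\mu_q+x_q^2/4 .
\]
Apply \eqref{Birkhoff} to finite abelian quotients of $H$. It shows that $H$ has at least $\prod_qp^{\mu_q(r_q(H)-\mu_q)}$ subgroups of index $m_0=\prod_qp^{\mu_q}$. For $m=m_0[G:H]$ this gives
\[
a_m(G)\geq m_0^{\rho-1}[G:H]^\rho\exp(c/4)\geq m^{\rho-1}\exp(c/4).
\]
As $c$ is arbitrary, $\alpha(G)\geq\rho-1$. The proof for $L$ is the same, because every additive subgroup between $B^2$ and $B$ is a subring.
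\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}
Inequality \eqref{def sigma} holds trivially for $\rho=n$. Let $\rho\leq n$ be any number for which it holds, with constant $c\geq0$. Then $L\otimes\Z_p$ satisfies \eqref{H} with constant $c/\log p$, for every relevant prime $p$. The numbers $a_m(L)$ are multiplicative in $m$. By Theorem \ref{local},
\[
a_m(L)\leq\tau(m)^{\kappa'}m^{\rho+C_0t},
\]
where $\tau$ is the divisor function and $\kappa'$ depends only on $n$ and $c$. Hence $\alpha(L)\leq\rho+C_0t+1$. Together with Lemma \ref{lower}, this proves the assertion. \qed

\subsection{Proof of Theorem \ref{main}(1)}
By Lemma \ref{lower} and part (2), it suffices to prove the following.

\begin{lemma}\label{comparison}
Let $G$ be as in Theorem \ref{main}, and let the Lie ring $L$ be a full lattice in its Lie algebra. Then $\sigma(L)\leq\sigma(G)$ and $\alpha(G)\leq\alpha(L)+1$.
\end{lemma}
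\begin{proof}
Choose a normal subgroup $N$ of finite index in $G$. In the virtually nilpotent case we take a $\mathfrak T$-group. In the analytic case we take a uniform pro-$p$ group with $\log N\subseteq L$; see \cite{DDMS} for the facts about uniform groups used below.

Let $B\subseteq L$ be a subring of finite index, and write $B_p=B\otimes\Z_p$. The term of degree $m$ of the Campbell--Hausdorff series has $p$-adic denominators at most $p^{2(m-1)}$. So for every sufficiently large $e$, independent of $B$, the set $H_p=\exp(p^eB_p)$ is an open subgroup of the pro-$p$ completion of $N$. For the same reason, $\exp(p^ex)\mapsto x+B_p^2$ is a homomorphism from $H_p$ onto $B_p/B_p^2$. The index of $H_p$ is a constant times $[L_p:B_p]$. In the nilpotent case, for almost all $p$, we may take $e=0$ and the constant is 1. The groups $H_p$ thus define a subgroup $H\leq G$ with $r_q(H)\geq r_q(B/B^2)$ for all $q$, whose index is a constant times $[L:B]$. This proves that $\sigma(L)\leq\sigma(G)$.

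Next we show that $\alpha(N)\leq\alpha(L)$. If $N$ is a $\mathfrak T$-group, the zeta functions of $N$ and $L$ have the same local factors at almost all primes \cite[Theorem 4.1]{GSS}. Removing finitely many local factors changes neither abscissa of convergence \cite{dSG}, so equality holds; see also \cite{Su3}. Suppose now that $N$ is uniform. Every open $H\leq N$ has a uniform subgroup $H_0$ of index at most $p^b$ that is normal in $H$, where $b$ depends only on $h$. Then $\log H_0$ is a subring of $\log N$ of index $[N:H_0]$. The group $H$ is a union of cosets of $H_0$ inside $\{g\in N:g^{p^b}\in H_0\}$, and the Haar measure of this set is at most $p^{bh}$ times that of $H_0$. So each $H_0$ arises from a bounded number of groups $H$, and $\alpha(N)\leq\alpha(L)$.

Finally we show that $\alpha(G)\leq\alpha(N)+1$ (cf.\ \cite{Sh}). Here the implied constants depend on $G$. Consider the subgroups $H$ of index at most $m$ with given $HN$ and given $H_0=H\cap N$. They correspond to complements of $A=\on N_N(H_0)/H_0$ in $\on N_{HN}(H_0)/H_0$. The group $A$ is nilpotent of order at most $m$, so its derived length is $O(\log\log m)$. Each factor $V$ of its derived series is generated by $h$ elements. Hence $|H^1(F,V)|=O(1)$ for every action of $F=HN/N$ on $V$. By induction along the derived series, the complements form at most $(\log m)^{O(1)}$ conjugacy classes, each of size at most $m$. The inequality follows.
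\end{proof}

\section{Computing the invariant $\sigma$}\label{S5}
\noindent Put $\rho_0=(3-2\sqrt2)n$, the smaller root of $(n-\rho)^2=4\rho n$. For any ring $L$ of rank $n$, the subring $B=p^aL$ has index $p^{an}$ and satisfies $\lambda_u(B/B^2)=n$ for $u\leq a$. Letting $a\to\infty$, we get
\begin{equation}\label{universal}
\sigma(L)\geq\rho_0.
\end{equation}
Upper bounds will come from the next lemma.

\begin{lemma}\label{GIT}
Let $\Lambda$ and $\Gamma$ be free modules of ranks $v$ and $w$ over $\Z$, or over $\Z_p$ for a single prime $p$. Let $\phi:\Lambda\times\Lambda\to\Gamma$ be semistable. There are numbers $c_p\geq0$, almost all zero, such that for every lattice $D\subseteq\Lambda\otimes\Z_p$ the span $\phi(D,D)$ is a lattice in $\Gamma\otimes\Z_p$ with
\[
\ind\phi(D,D)\leq\frac{2w}v\ind D+c_p .
\]
\end{lemma}
\begin{proof}
The invariants are spanned by polynomials with integer coefficients. Choose such an invariant $f$, homogeneous of degree $m>0$, with $f(\phi)\neq0$. Let $\Gamma'$ be a lattice containing $\phi(D,D)$. In bases of $D$ and $\Gamma'$ the map $\phi$ has integral coefficients, so the value of $f$ on these coefficients is integral. By invariance and homogeneity, the valuation of this value is
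\[
v_p(f(\phi))+\frac{2m}v\ind D-\frac mw\ind\Gamma'.
\]
Hence $\ind\Gamma'\leq\frac{2w}v\ind D+\frac wmv_p(f(\phi))$ for every such $\Gamma'$, which proves both assertions.
\end{proof}

Semistability is unaffected by field extensions. By the Kempf--Ness theorem \cite{KN}, a complex bilinear map is semistable if, in some bases, its coefficients $\phi_{abc}$ are real and the three matrices
\begin{equation}\label{marginals}
\Big(\sum_{b,c}\phi_{abc}\phi_{a'bc}\Big)_{a,a'},\qquad\Big(\sum_{a,c}\phi_{abc}\phi_{ab'c}\Big)_{b,b'},\qquad\Big(\sum_{a,b}\phi_{abc}\phi_{abc'}\Big)_{c,c'}
\end{equation}
are non-zero scalars. Indeed, the orbit of the map is then closed and does not contain 0.

\subsection{Semisimple rings}
\begin{proposition}\label{semisimple}
Let $L$ be a Lie or associative ring additively isomorphic to $\Z^n$ or $\Z_p^n$. If $L\otimes\Q$ is semisimple, then $\sigma(L)=(3-2\sqrt2)n$.
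\end{proposition}
\begin{proof}
Over an algebraic closure the algebra is split and defined over $\Q$, so semistability of the product can be checked over $\mathbb C$. In the Lie case, take a basis of the compact real form that is orthonormal for the negative of the Killing form. The structure constants are then totally antisymmetric, and the matrices \eqref{marginals} are the identity. In the associative case the same holds for the basis formed by the elements $d^{-1/2}E_{ab}$ of each factor $M_d(\mathbb C)$.

Let $B$ be a subring of finite index in $L\otimes\Z_p$. By Lemma \ref{GIT}, $\ell(B/B^2)\leq\ind B+c_p$. By convexity, for $0\leq\lambda\leq n$,
\[
(\lambda-\rho_0)_+^2\leq\frac\lambda n(n-\rho_0)^2=4\rho_0\lambda .
\]
Hence $S_{\rho_0}(B/B^2)\leq4\rho_0(\ind B+c_p)$. Multiplying by $\log p$ and summing over $p$, we obtain $\sigma(L)\leq\rho_0$. The reverse inequality is \eqref{universal}.
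\end{proof}

\begin{proof}[Proof of Corollary \ref{cor semisimple}]
Combine Theorem \ref{main}(1) with Proposition \ref{semisimple}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor orders}]
Let $\mc O$ be the ring of integers of $K$. An order of index $m$ is a subring of $\mc O$ with discriminant $m^2\on{disc}\mc O$. So $2\alpha_K\leq\alpha(\mc O)\leq\rho_0+Cn^{15/16}$, by Theorem \ref{main}(2) and Proposition \ref{semisimple}.

For the lower bound we follow \cite{Br}. Every additive group between $\Z+p^2\mc O$ and $\Z+p\mc O$ is an order. This gives at least $p^{d(n-1-d)}$ orders of index $p^{n-1+d}$. Take $d=\lfloor(\sqrt2-1)(n-1)\rfloor$ and let $p\to\infty$. We get $2\alpha_K\geq\rho_0-O(1)$.
\end{proof}

\subsection{Groups of class 2}
\begin{proof}[Proof of Corollary \ref{cor class 2}]
Put $w=h-v$. Take a Lie ring $L=\Lambda\oplus\Gamma$ that is a full lattice in $\mathfrak n$, with $\Gamma=L\cap[\mathfrak n,\mathfrak n]$. We claim that $\sigma(L)$ is the least $\rho\in[v,h]$ with $(h-\rho)^2\leq2\rho v$. This is the maximum in the statement, so the corollary will follow from Theorem \ref{main}(1).

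Suppose that $\rho\leq h$ satisfies \eqref{def sigma} for $L$. Taking $B=L$ shows that $\rho\geq v$. The subring $B=p^a\Lambda+\Gamma$ has index $p^{av}$, and $r_{p^u}(B/B^2)=h$ for $u\leq2a$. Letting $a\to\infty$ gives $(h-\rho)^2\leq2\rho v$.

Conversely, suppose that $\rho\in[v,h]$ satisfies this inequality, and let $B$ be a subring of finite index in $L\otimes\Z_p$. Apply Lemma \ref{GIT} to the projection of $B$ to $\Lambda\otimes\Z_p$. It shows that $B/B^2\cong\Z_p^v\oplus T$, where $T$ has rank at most $w$ and length at most $\frac{2w}v\ind B+c_p$. For $0\leq x\leq w$, convexity gives
\[
(v+x-\rho)_+^2\leq\frac xw(h-\rho)^2\leq\frac{2\rho v}w\,x .
\]
Hence $S_\rho(B/B^2)\leq4\rho\ind B+2\rho vc_p/w$, and the claim follows.
\end{proof}

For example, let $N$ be the Heisenberg group over the ring of integers of a number field of degree $d$. Its complex Lie algebra is a sum of $d$ Heisenberg algebras, and the matrices \eqref{marginals} are scalar in the standard basis. So $\alpha(N)=2d+O(d^{15/16})$.

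\subsection{Remark on the error term}
Theorem \ref{main} is an asymptotic statement. It gives no new information in small dimension, and it says nothing about the order of the pole of $\zeta_G(s)$ at $\alpha(G)$. The exponent $15/16$ results from balancing the stages in Section \ref{S3}, and we have no reason to think it is optimal.

\begin{question}
Is $\alpha(G)-\sigma(G)$ bounded above by an absolute constant, for the groups of Theorem \ref{main}?
\end{question}

The definition of $\sigma(G)$ and the proof of Lemma \ref{lower} apply to every finitely generated group of polynomial subgroup growth.

\begin{question}
Does $\alpha(G)=\sigma(G)+o(h(G))$ hold for all polycyclic groups?
\end{question}

\end{document}
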